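\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{conj}[prop]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\m}{\mathfrak m}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\heat}{(\partial_t-\Delta)}

\begin{document}

\title{Perelman's compactness theorem for $\kappa$-solutions in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space of pointed $n$-dimensional $\kappa$-solutions of the Ricci flow is compact modulo scaling for every $n$. The issue is whether limits have bounded curvature. We settle it by a structure theorem that assumes no curvature bound: the universal cover of a noncollapsed ancient solution with nonnegative curvature operator which satisfies Hamilton's Harnack inequality is a product of compact solutions, steady gradient solitons and a Euclidean space. As an application, simply connected $\kappa$-solutions are noncollapsed with a constant depending only on the dimension.
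\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Ancient $\kappa$-solutions model the singularities of three-dimensional Ricci flow. The basic fact about them is Perelman's theorem that they form a compact space modulo scaling \cite[11.7]{P}. In dimension three they are now classified \cite{Bre-anc,BDS}. In higher dimensions there are many more examples, such as Lai's steady solitons \cite{Lai} and the ovals of \cite{Has,BL}.

Perelman's argument produces a smooth limit in every dimension. Its last step, that the limit has bounded curvature, rests on the absence of arbitrarily small necks $\Sp^2\times\R$. This does not extend to necks $\Sp^m\times\R^k$ with $k\ge2$. One is therefore led to the following larger class (cf.\ \cite{RF3,DZ}).

\begin{defi}
Let $(M^n,g(t))$, $t\le 0$, be a complete, connected, nonflat Ricci flow with $\Rm\ge0$ which is $\kappa$-noncollapsed at all scales. It is a \emph{$\kappa$-solution} if its curvature is bounded. It is a \emph{$\kappa$-solution with Harnack} if, with no bound on the curvature,
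\begin{equation}\label{harnack}
M_{ab}W_aW_b+2P_{abc}U_{ab}W_c+R_{abcd}U_{ab}U_{cd}\ge0
\end{equation}
for all vectors $W$ and $2$-forms $U$. Here $P_{abc}=\nabla_aR_{bc}-\nabla_bR_{ac}$ and $M_{ab}=\Delta R_{ab}-\frac12\nabla_a\nabla_bR+2R_{acbd}R_{cd}-R_{ac}R_{bc}$. We denote the second class by $\K_n(\kappa)$.
\end{defi}

By \cite{Ham93}, $\kappa$-solutions and their nonflat limits lie in $\K_n(\kappa)$. Compactness of $\kappa$-solutions is known under uniform pinching conditions \cite{Bre-surg,CL}, when the asymptotic shrinker is $\Sp^{n-1}\times\R$ \cite{LZ}, and in the K\"ahler case \cite{Li}. Our main result needs no additional hypothesis.

\begin{theo}\label{main}
Let $n\ge2$ and $\kappa>0$. Every sequence $(M_j,g_j(t);p_j)$ of $n$-dimensional $\kappa$-solutions with $R(p_j,0)=1$ has a subsequence that converges in the Cheeger--Gromov sense to a $\kappa$-solution.
\end{theo}

We deduce it from a description of all flows in $\K_n(\kappa)$.

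\begin{theo}\label{structure}
The universal cover of a flow in $\K_n(\kappa)$ is a product of a Euclidean space and of flows of the following kinds:
\begin{enumerate}
\item[(i)] shrinking irreducible compact symmetric spaces;
\item[(ii)] compact ancient solutions with $\Rm>0$;
\item[(iii)] steady gradient Ricci solitons with $\Rm>0$.
\end{enumerate}
In cases {\rm(ii)} and {\rm(iii)} the asymptotic shrinker is a product of round spheres and a Euclidean space. In particular, every $\kappa$-solution with Harnack has bounded curvature.
\end{theo}

As an application we obtain universal noncollapsing.

\begin{cor}\label{universal}
There is $\kappa_0(n)>0$ such that every simply connected $n$-dimensional $\kappa$-solution is $\kappa_0(n)$-noncollapsed. Hence these solutions, for all $\kappa$ together, form a compact space modulo scaling.
\end{cor}

Our starting point was the work of Zhao--Zhu \cite{ZZ} on blow-downs of steady solitons with nonnegative curvature away from a compact set. Their argument uses the classification of the three-dimensional split limit flows, and they propose higher-dimensional versions. Theorem \ref{structure} applies to such limit flows in every dimension, because on a steady soliton \eqref{harnack} holds wherever $\Rm\ge0$.

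Recent classification results concern special dimensions or special asymptotics. Hebbar \cite{Heb} treats $\kappa$-solutions asymptotic to $\Sp^{n-1}\times\R$, and Bamler--Lai \cite{BL} those asymptotic to $\Sp^{n-k}\times\R^k$ with dominant linear mode. Four-dimensional steady solitons are studied in \cite{Deng,Fang} and four-dimensional $\kappa$-solutions in \cite{4d}. We know of no earlier proof of Theorem \ref{main} for $n\ge5$. We do not classify the factors (ii) and (iii).

The main new difficulty is that the asymptotic shrinker may have several curved factors. Such shrinkers have unstable deformations with no symmetry, and we exclude them using the sign of the curvature between different factors. The same sign then produces the soliton potential. We borrow from Brendle \cite{Bre-3d,Bre-anc} the idea of improving approximate Killing fields by the heat equation, and from Simon \cite{Sim} the three-annulus argument. A rank-one argument close to the one in Lemma \ref{local} also appears in \cite{4d}.

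The paper is organized as follows. Section 1 collects known facts and reduces Theorem \ref{structure} to the case $\Rm>0$. In Section 2 we show that the asymptotic shrinker is then a product of spheres and a Euclidean space. Section 3 contains estimates for linear equations which need no curvature bound. We use them in Section 4 to extend the rotations of the spheres to isometries, and in Section 5 to construct the soliton potential. The main results are proved in Section 6.

\section{$\kappa$-solutions with Harnack}

We use the following facts about flows in $\K_n(\kappa)$.

\smallskip
(A) \cite[Theorem 20.9]{RF3}, cf.\ \cite[Theorem 3.3]{DZ}. A pointed sequence with $R(p_j,0)$ bounded subconverges to a flow in $\K_n(\kappa)$ or to flat $\R^n$. Consequently
\begin{equation}\label{deriv}
|\nabla^l\Rm|\le C_lR^{1+l/2},\qquad 0\le\partial_tR\le CR^2 .
\end{equation}

(B) \cite[Section 7]{P}, \cite{Ye}. The reduced distance $\ell=\ell_w$ from $w=(x,t)$ satisfies, at time $s=t-\sigma$,
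\begin{equation}\label{ell}
R+|\nabla\ell|^2+|\partial_s\ell|\le\frac{C\ell}{\sigma},\qquad(\partial_s-\Delta)\ell\ge\frac{\ell-n/2}{\sigma},\qquad\min\ell\le\frac n2 .
\end{equation}
Differential inequalities for $\ell$ hold in the barrier and distribution senses. We call $z$ a \emph{center} of $w$ at time $s$ if $\ell_w(z,s)\le n/2$.

(C) \cite[11.2]{P}, \cite{Ye}. As $\sigma\to\infty$, the flows rescaled by $\sigma^{-1}$ around centers at time $t-\sigma$ subconverge to a nonflat shrinking soliton $\C$, and $\ell$ converges to its potential. By \cite[Corollary 4]{MW},
\[
\C=(N\times\R^k)/\Gamma,
\]
where $N$ is a simply connected compact symmetric space and $\Gamma$ is finite. There are finitely many such spaces for given $n$ and $\kappa$ \cite[Section 2]{Li}. Since the set of limits is connected, $\C$ does not depend on the subsequence.

\smallskip
In the proofs of (B) and (C), an upper curvature bound is needed only to obtain the Harnack inequality, which we assume. The rest of the theory of $\ell$ needs only $\Ric\ge0$; see \cite{Ye}.

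\begin{lem}\label{centers}
Let $z$ be a center of $(x,t)$ at time $s=t-\sigma$.
\begin{enumerate}
\item[(a)] $R(z,s)\le C/\sigma$ and $d_t(x,z)\le C\sqrt\sigma$. The functions $1+\ell(\cdot,s)$ and $1+d_s(z,\cdot)^2/\sigma$ are uniformly comparable.
\item[(b)] Let $s<t'\le t$. Let $z_1$ be a center of $(x,t)$ at time $t'$, with $z_1=x$ if $t'=t$, and let $z'$ be a center of $(x',t')$ at time $s$. Then $d_s(z,z')\le d_{t'}(z_1,x')+C\sqrt\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma$ be a minimizing $\mathcal L$-geodesic ending at time $s$ at a point where $1+\ell=A$. At backward time $u$ we have $\ell\le A\sqrt{\sigma/u}$ on $\gamma$. Put $v=A^{1/2}\sigma^{1/4}u^{-3/4}$. By \eqref{ell}, $|\gamma'|\le Cv$, and $R\le Cv^2$ on the ball of radius $v^{-1}$ around $\gamma(u)$. By \cite[8.3(b)]{P}, the distance between two such geodesics grows at a rate bounded by $C$ times the sum of their functions $v$. Now $\int_0^\sigma v\,du=4\sqrt{A\sigma}$ and $g(t)\le g(t-u)$. Together with \eqref{ell}, this gives (a) and (b).
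\end{proof}

Given points $w_j=(x_j,t_j)$ and scales $\sigma_j$, consider the flows $\sigma_j^{-1}g(t_j+\sigma_jt)$, based at centers of $w_j$ at time $t_j-\sigma_j$. By (A) and Lemma \ref{centers} they subconverge on $(-\infty,0)$. We call the limit a \emph{limit flow at $w_j$}. Centers of $w_j$ at time $t_j-\Lambda\sigma_j$ converge to points within $C\sqrt\Lambda$ of the centers of the base point of the limit.

We call a flow \emph{standard} if it is flat or satisfies the conclusion of Theorem \ref{structure}.

\begin{lem}\label{reduction}
A flow in $\K_n(\kappa)$ is standard if it is standard on some interval $(-\infty,T]$. If Theorem \ref{structure} holds in dimensions less than $n$, then a flow in $\K_n(\kappa)$ is standard unless $\Rm>0$ everywhere.
\end{lem}

\begin{proof}
By \eqref{deriv}, a curvature bound at one time persists for a definite time. By uniqueness \cite{CZ}, so does the product structure. The curvature of a compact factor stays bounded up to time $0$, since the flow is smooth, and that of a steady factor has constant supremum. This proves the first statement.

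By the strong maximum principle \cite{Ham86}, the image of $\Rm$ is a parallel Lie algebra bundle which is nondecreasing in $t$. So it is constant for $t\le T$, for some $T$, and on this interval the de Rham factors of the universal cover evolve separately. They satisfy \eqref{harnack}. They are also noncollapsed. Indeed, by (C) all reduced volumes of the product have a uniform positive lower bound. Reduced volume is multiplicative and at most $1$, and a lower bound for it implies noncollapsing \cite[7.3]{P}.

It remains to consider the irreducible case. By Berger's list, the flow is symmetric, Einstein, K\"ahler, or has holonomy $SO(n)$. In the Einstein case it is compact and symmetric \cite{Tac}. By \cite[Theorem 1.1]{Li}, a complete noncollapsed ancient K\"ahler--Ricci flow with nonnegative bisectional curvature is the product of a compact Hermitian symmetric space and a flat factor; no curvature bound is assumed there. Finally, holonomy $SO(n)$ gives $\Rm>0$.
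\end{proof}

In particular, flows in $\K_2(\kappa)$ are round. From now until Section 6 we assume:

\smallskip
(H) \emph{$n\ge3$, and $M\in\K_n(\kappa)$ is simply connected with $\Rm>0$. Theorem \ref{structure} holds in lower dimensions. If $M$ is compact, it also holds for all noncompact $n$-dimensional flows.}

\smallskip
We fix $p\in M$ and put $\tau=-t$, $\ell=\ell_{(p,0)}$ and $\rho=\sqrt{1+\ell}$. Let $p_\tau$ be a minimum point of $\ell$ at time $-\tau$. By \eqref{ell},
\begin{equation}\label{rho}
R\le\frac{C\rho^2}\tau,\qquad|\nabla\rho|^2\le\frac C\tau,\qquad\heat\rho\ge\frac{\rho/2-n}{\tau}.
\end{equation}
After rescaling, the regions $\{\rho\le L\}$ converge to compact regions of $\C$ as $\tau\to\infty$.

\section{Topology of the asymptotic shrinker}

The aim of this section is to prove

\begin{prop}\label{spheres}
Under {\rm(H)}, $\C=\Sp^{m_1}\times\dots\times\Sp^{m_b}\times\R^k$ with all $m_i\ge2$.
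\end{prop}

A sphere in $\C$ of low dimension is contractible in $M$. We will carry its null-homotopy into the distant past, where it takes place inside $\C$.

\subsection{Pushing homotopies into the past}

Let a finite graph be mapped into space-time. Choose $\sigma_0$ so small that the flow is almost flat at scale $\sqrt{\sigma_0}$ near the graph. Subdivide the graph until its edges are negligible at this scale, in space and in time, and put $\sigma_i=2^i\sigma_0$. For a vertex $w$ at time $t_w$, let $z_0(w)$ be a center of $w$ at time $t_w-\sigma_0$. Let $z_{i+1}(w)$ be a center of $(z_i(w),t_w-\sigma_i)$ at time $t_w-\sigma_{i+1}$. By Lemma \ref{centers}, $z_i(w)$ lies within $C\sqrt{\sigma_i}$ of a center of $w$.

We can extend each $z_i$ over the edges by paths of length at most $C_1\sqrt{\sigma_i}$, so that $z_i$ is homotopic to $z_{i+1}$ with each edge staying within $C_2\sqrt{\sigma_i}$ of the centers of its vertices. Indeed, lift a path of length at most $C_1\sqrt{\sigma_i}$, together with the $\mathcal L$-geodesics from its ends, to the universal cover of a limit flow. By Lemma \ref{centers}(b) the new end points are at distance at most $(C_1+C)\sqrt{\sigma_i}$, which is less than $C_1\sqrt{\sigma_{i+1}}$ for large $C_1$. Join them by a segment. The required homotopy exists in the cover and is compact, so (A) gives a uniform $C_2$. We call $z_i$ the \emph{$i$-th image} of the graph.

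A sequence of discs in space-time is \emph{admissible} if every limit flow at points of these discs, for any scales, is standard.

\begin{lem}\label{discs}
Let $\tau_j\to\infty$, and let maps $c_j:\Sp^d\to\{\rho\le L_0\}\times\{-\tau_j\}$ converge to $c:\Sp^d\to\C$. Suppose that the $c_j$ bound an admissible sequence of discs.
\begin{enumerate}
\item[(a)] If $d=1$, then $c$ is null-homotopic.
\item[(b)] If $\C=S\times\C'$, where $S$ is an irreducible simply connected compact symmetric space other than a round sphere, then the projection of $c$ to $S$ is null-homotopic.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Triangulate the disc finely and form the images of its $1$-skeleton. Call a triangle \emph{trivial at stage $i$} if the $i$-th image of its boundary is contractible in the ball of radius $L_1\sqrt{\sigma_i}$ around one of its vertices. Here $L_1$ is a large constant depending on $C_1$ and $n$. Every triangle is trivial at stage $0$.

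For large $j$, a triangle that is trivial at one stage is trivial at some later stage. If not, pass to a limit flow $M'$ at the stage in question. The later images converge to loops in $M'$, all homotopic to a contractible loop. So they lift to closed loops near the centers of a fixed point in the universal cover of $M'$. Since $M'$ is standard, this cover has a simply connected asymptotic shrinker. Hence the late loops contract in balls of radius $\frac12L_1\sqrt{\sigma_i}$, a contradiction.

Fix a large $j$. For all large $i$, the whole $i$-th image and its homotopy to the next one lie in a region close to $\C$. So each loop in the skeleton has a well-defined conjugacy class in $\Gamma$, and that of each triangle is trivial. Thus the class of the boundary is trivial. But all images of the boundary, and the homotopies between them, lie in regions $\{\rho\le C\}$ at times $t\le-\tau_j$. So this class is that of $c$.

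(b) Let $H$ be the isometry group of $S$, and embed $S$ equivariantly in a Euclidean space. We choose constants in this order: $\epsilon$ small, $L$ large, $\eta$ small. Put
\[
P(w,\sigma)=\{(z,s):\ \sigma/L\le t_w-s\le L\sigma,\ \ell_w(z,s)\le L\}.
\]
Suppose that the flow rescaled at $(w,\sigma)$ is $\eta$-close to a product flow $S\times M''$, whose first factor becomes extinct at time $t_w+T$ with $T\le2\sigma$. We call the induced map $P(w,\sigma)\to S$ an \emph{$\eta$-projection}. A map that is $\epsilon$-close in $C^0$ to an $\eta$-projection is a \emph{chart}.

Suppose two $\eta$-projections, at scales with ratio at most $2$, are $100\epsilon$-close on their common domain. Then they differ by an element of $H$, and have the same $T$, up to relative errors that tend to $0$ with $\eta$. Indeed, in a limit both are projections to irreducible de Rham factors, and these factors cannot be orthogonal.

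\smallskip\noindent
$\mathbf{Claim}$. Suppose a point $w$ of the $j$-th disc has charts at a nondecreasing unbounded sequence of scales, with consecutive ratios at most $2$ and consecutive charts $10\epsilon$-close. Then the first chart is $2\epsilon$-close to an $o(1)$-projection, as $j\to\infty$.

\smallskip
Let $M'$ be a limit flow at the first scale. Its asymptotic shrinker is $2\eta$-close to a product with factor $S$. There are finitely many shrinkers, so for small $\eta$ it is such a product. As $M'$ is standard, this factor splits off the universal cover of $M'$. By Lemma \ref{centers}(b) in the cover, each deck transformation is represented by a loop in the shrinker, so it acts trivially on $S$. Thus $M'=S\times M''$, and the charts at large scales are $2\epsilon$-close to the projection, up to $H$. By the previous paragraph this passes from each chart to the preceding one. The claim follows.

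Fix a large $j$. At very large scales, all $P(w,\sigma)$ lie in one region close to $\C$, and the projection of $\C$ gives common charts for all $w$. Suppose that we have reached a continuous scale $\sigma(w)$ and charts $\theta_w$ depending continuously on $w$. By the claim, $T(w)$ is determined up to $o(\sigma)$. Let $\hat T$ be a continuous approximation of it, and put $\sigma'=\min\{\sigma,\max\{\sigma/2,\hat T\}\}$. Near each $w$, the claim provides an $o(1)$-projection at scale $\sigma'$ that is $3\epsilon$-close to $\theta_w$. Average these with a partition of unity on the disc, and project back to $S$. The maps being averaged differ, up to $o(1)$, by elements of $H$ within $C\epsilon$ of the identity. So the average is within $C\epsilon^2+o(1)$ of a projection. It is therefore a continuous family of charts at scale $\sigma'$, and is $10\epsilon$-close to $\theta_w$.

The flow is almost flat at small scales near the compact disc, so $\sigma$ stays bounded below. Thus after finitely many steps $\sigma(w)\le2T(w)$ everywhere. By Lemma \ref{centers}, $\theta_w$ then maps the centers of $w$ at time $t_w-2\sigma/L$ into a set of diameter at most $2\epsilon+CL^{-1/2}\le3\epsilon$. Averaging once more gives a continuous map from the disc to $S$.

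On the boundary, all scales used are at least $\tau_j/2$. So each $\theta_w$ is close to the projection of $\C$ followed by an element of $H$ depending continuously on $w$. This map $\Sp^d\to H$ is constant at first and, up to a constant factor, changes by $O(\epsilon)$ at each step. Hence it is null-homotopic, and the boundary value of our map is homotopic to an isometric image of the projection of $c$.
\end{proof}

\subsection{Admissible discs}

Let $\lambda(w,\sigma)$ be the maximum, over the centers of $w$ at time $t_w-\sigma$, of $\sigma$ times the least eigenvalue of $\Rm$. We call $w$ \emph{$\delta$-good} if $\lambda(w,\sigma)\le\delta$ for all $\sigma$. By Lemma \ref{reduction}, a sequence of discs consisting of $o(1)$-good points is admissible.

We call $(x,t)$ \emph{$(\epsilon,d)$-straight} if $x$ is a vertex of a triangle in $(M,g(t))$ whose sides at $x$ have lengths in $[d/2,2d]$ and whose comparison angle at $x$ is at least $\pi-\epsilon$.

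\begin{lem}\label{good}
Given $\delta>0$, there are $\epsilon,\delta_1\in(0,\delta)$ with the following property. Let $w_0=(x_0,t_0)$ satisfy $\lambda(w_0,\sigma)\le\delta_1$ for all $\sigma\ge\epsilon^2d^2$. Let $w=(x,t)$ be $(\epsilon,d)$-straight, with $0\le t_0-t\le\epsilon^2d^2$. Suppose $x$ is within $2d$ of a center of $w_0$ at time $t$, or of $x_0$ if $t=t_0$. Then $w$ is $\delta$-good.
\end{lem}

\begin{proof}
Let $\sigma\le\epsilon^2d^2$. By Lemma \ref{centers}, passing to centers at time $t-\sigma$ changes the sides of the triangle by at most $C\sqrt\sigma$. So limit flows as $\epsilon\to0$ contain a line, and $\lambda(w,\sigma)\le\delta$ for small $\epsilon$.

For $\sigma\ge\epsilon^2d^2$, the centers of $w$ and $w_0$ at time $t-\sigma$ are within $C\epsilon^{-1}\sqrt\sigma$ of each other. The kernel of $\Rm$ in a limit flow is parallel. So $\lambda(w,\sigma)\le\delta$ if $\delta_1$ is small.
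\end{proof}

In a complete manifold of nonnegative curvature, all points far enough from a fixed point $x$ are $(\epsilon,d)$-straight, where $d$ is their distance to $x$. More precisely, among any $N(\epsilon)$ widely separated radii $r$ there is one for which this holds on the annulus $\{r/10\le d\le10r\}$. Otherwise, by Toponogov's theorem, the directions from $x$ to the exceptional points would be pairwise separated by a definite angle.

\begin{lem}\label{annulus}
Let $M$ be noncompact and $\delta>0$. If $w=(x,t)$ is not $\delta$-good, there are $\sigma$ and $r$, with $\lambda(w,\sigma)\ge\delta_1$ and $\sqrt\sigma\le r\le C(\delta)\sqrt\sigma$, such that the following holds. The annulus $\{r/10\le d_t(x,\cdot)\le10r\}$ at time $t$ is $\delta$-good, and each loop in it is contractible through $\delta$-good points of space-time.
\end{lem}

\begin{proof}
Since $k\ge1$, we have $\lambda(w,\sigma)\to0$ as $\sigma\to\infty$. Choose $\sigma$ with $\lambda(w,\sigma)\ge\delta_1$ and $\lambda(w,\sigma')\le\delta_1$ for all $\sigma'\ge2\sigma$, and normalize $\sigma=1$. By (A) it suffices to find a bounded $r$ along a sequence of such points which converges to a limit flow $M'$.

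At time $-1$, $M'$ is noncompact with $\Rm>0$, so it is diffeomorphic to $\R^n$. Choose a large Euclidean ball $\Omega_1\subset M'$ outside which all points are $\epsilon/2$-straight relative to the base point. Next choose a bounded $r$, much larger than the diameter of $\Omega_1$, for which the annulus at time $t$ is $\epsilon/2$-straight. Finally choose a Euclidean ball $\Omega_2$ containing the ball of radius $100r$.

Transplant $\Omega_2\setminus\Omega_1$ to $M$ at time $t-1$. By Lemma \ref{good}, this set and the annulus are $\delta$-good. So are all points at times in $[t-1,t]$ that lie within a fixed distance of centers of points of the annulus, because $r$ is large. The successive images of a loop in the annulus therefore give a homotopy, through $\delta$-good points, to a loop in $\Omega_2\setminus\Omega_1$. This set is simply connected, since $n\ge3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spheres}]
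A non-round factor $S$ is not a homotopy sphere, so $\pi_d(S)\neq0$ for some $d\le\frac12\dim S$. By Lemma \ref{discs}, it suffices to find admissible discs, first for loops and then for such spheres.

\smallskip
\emph{Case 1: $M$ is compact.} Then $M$ is diffeomorphic to $\Sp^n$ \cite{BW}. If $\C$ is compact, it is diffeomorphic to $M$ and hence round. Otherwise all limit flows at times tending to $-\infty$ are noncompact. So any discs in the slices $M\times\{-\tau_j\}$ are admissible by (H).

\smallskip
\emph{Case 2: $M$ is noncompact.} Then $M$ is diffeomorphic to $\R^n$. Fix $\delta>0$ and a large $j$, and fill the loop $c_j$ by a disc at time $-\tau_j$. To each point $x$ of the disc that is not $\delta$-good, Lemma \ref{annulus} assigns a radius $r(x)$. These radii are bounded above and below. Limit flows at points of $c_j$ are flat or equal to $\C$. Hence for large $j$ no ball $B(x,10r(x))$ meets $c_j$.

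Successively choose such points $x_a$ outside the balls $B(x_1,r(x_1)),\dots$ already chosen, with radius at least half the remaining supremum. Since the annuli are $\delta$-good, the balls $B(x_a,2r(x_a))$ are disjoint, so the process stops. Cut the disc along loops in the annuli and fill the outermost loops by Lemma \ref{annulus}. We get a $\delta$-good disc. Letting $\delta\to0$ slowly, Lemma \ref{discs}(a) gives $\Gamma=1$.

Now take a ray from $p_{\tau_j}$ at time $-\tau_j$. By \cite{GW}, its Busemann function can be approximated by a smooth convex function $\beta$ with $|\nabla\beta|\le1+o(1)$. After rescaling, $\beta$ converges to a convex function on $N\times\R^k$, which is constant on the fibers $N$ and has slope $1$ along the limit ray. Place $c_j$ in a fiber through an interior point of this ray. Then $|\nabla\beta|\ge1-o(1)$ on $c_j$, and by convexity along the upward gradient lines from $c_j$.

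Points on these lines are therefore $o(1)$-straight, and $o(1)$-good by Lemma \ref{good}. For fixed $j$, the same lemma shows that all points outside a large Euclidean ball are as good as we wish. Push $c_j$ outside this ball along $\nabla\beta$ and contract it there, which is possible as $d\le n-2$. This gives admissible discs, and Lemma \ref{discs}(b) excludes non-round factors.
\end{proof}

\section{Linear estimates}

In Sections 3--5, $M$ is noncompact. Let $D_t$ be the time derivative in Uhlenbeck's frames. We consider the heat equation $D_tu=\Delta u$ for functions and vector fields, and the Lichnerowicz equation
\begin{equation}\label{lich}
D_th=\Delta h+2\Rm(h),\qquad\Rm(h)_{ab}=R_{acbd}h_{cd}.
\end{equation}
The Ricci tensor solves \eqref{lich}. So do $\nabla^2y$ and $L_Xg$, if $y$ and $X$ solve the heat equation (cf.\ \cite{Bre-anc}). Since $\Rm\ge0$, \eqref{lich} satisfies the comparison principle on compact domains.

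We call $u$ \emph{tame} if $|u|\le Ce^{C\rho}$ on compact time intervals, and we put
\[
\|u\|_\tau=\sup_Me^{-\rho}|u|(\cdot,-\tau).
\]
By \eqref{rho}, $\tau^{-C(A)}e^{A\rho}$ is a supersolution of the heat equation. So the heat equation has unique tame solutions. The next lemma is what replaces a curvature bound.

\begin{lem}\label{local}
Let $u$ be a tame solution of one of these equations, starting at time $-\tau_0$. At time $-\tau=-\tau_0/\Lambda$, where $\Lambda>1$,
\[
\tau^{l/2}|\nabla^lu|\le C(l,\Lambda)\,\|u\|_{\tau_0}\exp\big(3\Lambda^{-1/2}\rho\big).
\]
As $\Lambda\to1$ we may take $C(l,\Lambda)=C_l(\Lambda-1)^{-l/2}$.
\end{lem}

\begin{proof}
Let $P\ge0$ be the largest eigenvalue of $h\mapsto2\Rm(h)$. In all cases $\heat|u|\le P|u|$. In an eigenbasis of $h$, with sectional curvatures $K_{ab}$,
\[
2\langle\Rm(h),h\rangle=\sum_{a\ne b}2K_{ab}h_ah_b\le R|h|^2 .
\]
So $P\le R$, and equality forces $\Rm$ to have rank one. A flow in $\K_n(\kappa)$ with such a point is locally the product of a surface and a flat factor, by the strong maximum principle. The surface is round, so $\nabla R=0$. By (A) there is therefore $c>0$ such that at every point
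\begin{equation}\label{dichotomy}
P\le(1-c)R\qquad\text{or}\qquad|\nabla R|^2\le R^3/(27n^2).
\end{equation}

For small $\eta>0$ and $\gamma>0$ put
\[
v=|u|^{1+\eta}e^{-\psi},\qquad\psi=3n\eta\log(1+\tau R)+2(1+\eta)(\tau/\tau_0)^{1/2}\rho+\gamma\ell .
\]
The Cauchy--Schwarz inequality gives
\[
\heat v\le\big((1+\eta)P-\heat\psi+\eta^{-1}|\nabla\psi|^2\big)v .
\]
From $\heat R\ge2R^2/n$ we get $\heat\log(1+\tau R)\ge R/n-1/\tau$. With \eqref{ell} and \eqref{rho}, and for $\gamma$ small in terms of $\eta$, the bracket is at most
\[
(1+\eta)P-3\eta R+27n^2\eta\,|\nabla R|^2/R^2+C(\eta)/\tau .
\]
By \eqref{dichotomy} and \eqref{deriv}, this is at most $R+C/\tau$ for a suitable $\eta$. The volume form decreases at rate $R$, so
\[
\frac d{dt}\int_Mv\le\frac C\tau\int_Mv .
\]
The integration by parts is justified because $e^{-\gamma\ell}$ has Gaussian decay.

Initially $\int v\le C\tau_0^{n/2}\|u\|_{\tau_0}^{1+\eta}$. Let $\gamma\to0$, and apply local parabolic estimates at the scale $\sqrt\tau/\rho$. At this scale the geometry is bounded and $\rho$ varies by a bounded amount. The estimates cost only powers of $\rho$, which are absorbed by replacing the factor $2$ in the exponent by $3$.
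\end{proof}

For $\Lambda\ge16$ the exponent is less than $\rho$. Thus along $\tau_0\to\infty$, rescaled solutions with $\|u\|_{\tau_0}\le1$ subconverge to solutions on $\C$, and their norms converge at times $\tau\le\tau_0/16$.

On $\C$ we separate variables. A \emph{mode of rate $\nu$} is a self-similar solution of polynomial growth whose norm is proportional to $\tau^\nu$. Let $\pi_i$ be the metric of the $i$-th sphere, let $y_\alpha$ be the coordinates on $\R^k$, and put $G=\prod_iSO(m_i+1)$.

A spherical harmonic of degree $l$ on $\Sp^m$ contributes $\frac{l(l+m-1)}{2(m-1)}$ to the rate, and a Hermite polynomial of degree $l$ contributes $l/2$. The term $2\Rm$ contributes $-1$ on each $\pi_i$, a positive amount on trace-free tensors of one sphere, and $0$ on all other blocks. Spheres have no parallel $1$-forms. Hence:
\begin{enumerate}
\item[(S1)] The scalar modes of rate $\le\frac12$ are the constants and the $y_\alpha$.
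\item[(S2)] The modes of \eqref{lich} of rate $\le-\frac12$ are $\pi_i$, of rate $-1$, and $y_\alpha\pi_i$, of rate $-\frac12$.
\item[(S3)] The modes of \eqref{lich} of rate $\le0$ and zero $G$-average are spanned by $\theta\pi_j$, where $\theta$ is a first harmonic on some $\Sp^{m_i}$. Their rate is $-\frac{m_i-2}{2(m_i-1)}>-\frac12$. For $i=j$ they are Lie derivatives of the metric.
\end{enumerate}

Suppose $\nu$ is not a rate, and $u$ is a solution on $\C$ with $|u|\le e^{B\rho}$ at time $-1$. By the explicit heat kernel, there is $c>0$ such that
\begin{equation}\label{model}
u=u_-+u_+,\qquad\|u_+\|_{1/\Lambda}\le C(B)\Lambda^{-\nu-c},
\end{equation}
where $u_-$ is a sum of modes of rate less than $\nu$ with bounded coefficients. The same holds for derivatives.

\begin{lem}\label{three}
If $\nu$ is not a rate, there is $\Lambda$ such that for all large $\tau$ and all tame solutions on $M$,
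\[
\|u\|_{\Lambda\tau}>\Lambda^\nu\|u\|_\tau\quad\Longrightarrow\quad\|u\|_{\Lambda^2\tau}>\Lambda^\nu\|u\|_{\Lambda\tau}.
\]
\end{lem}

\begin{proof}
Otherwise we get a solution on $\C$ with $\|u\|_1\le\Lambda^{-\nu}$, $\|u\|_\Lambda=1$ and $\|u\|_{\Lambda^2}\le\Lambda^\nu$. By \eqref{model}, $\|u_+\|_\Lambda\le C\Lambda^{-c}$ and $\|u_-\|_1\le C\Lambda^{-\nu}$. The latter gives $\|u_-\|_\Lambda\le C\Lambda^{-c}$, which is impossible for large $\Lambda$.
\end{proof}

It follows that a nonzero ancient solution on $M$ with $\|u\|_\tau$ polynomially bounded has a \emph{rate} $\nu$. This means that $\|u\|_\tau=\tau^{\nu+o(1)}$, and that the rescalings of $u/\|u\|_\tau$ subconverge to nonzero modes of rate $\nu$.

The hypothesis of Lemma \ref{three} is an open condition. So these statements are uniform on any finite-dimensional space whose nonzero elements all have the same rate. In particular, the dimension of such a space is at most the multiplicity of that rate.

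\section{A symmetry theorem}

We first record some formulas for a $G$-invariant metric whose principal orbits are the products of spheres. The isotropy representations of the spheres are irreducible and inequivalent, so on the principal part the metric is locally $g_B+\sum r_i^2g_{\Sp^{m_i}}$. Let $\pi_i$ be the projection to the $i$-th sphere, and put
\[
s_i=\frac{r_i^2}{2(m_i-1)},\qquad\xi_i=\nabla\log r_i=\frac{\nabla s_i}{2s_i}.
\]
The sectional curvature is $(1-|\nabla r_i|^2)/r_i^2$ within the $i$-th sphere, and $-\langle\xi_i,\xi_j\rangle$ between two different spheres. Between the $i$-th sphere and the base it is given by the form $K_i=-\nabla_B^2r_i/r_i$. With $B_i=K_i+\xi_i\otimes\xi_i$,
\begin{equation}\label{hess}
\nabla\xi_i=-B_i+\sum_l\langle\xi_i,\xi_l\rangle\pi_l .
\end{equation}
Under the Ricci flow,
\begin{equation}\label{seq}
\heat s_i=-1-\frac{|\nabla s_i|^2}{s_i},\qquad(D_t-\Delta)\xi_i=\frac{\xi_i}{s_i}.
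\end{equation}
Hence $q_{ij}=-\langle\xi_i,\xi_j\rangle$ satisfies
\begin{equation}\label{qeq}
\heat q_{ij}=\Big(\frac1{s_i}+\frac1{s_j}\Big)q_{ij}+2\tr(B_iB_j)+2\sum_lm_lq_{il}q_{jl}.
\end{equation}
We put $q=\sum_{i<j}q_{ij}$.

\begin{prop}\label{symmetry}
For all large $\tau$ the flow on $M$ is invariant under an action of $G$, which converges to the standard action on $\C$ as $\tau\to\infty$. For $i\neq j$ and every $L$, the average of $\tau^2\tr(B_iB_j)$ over $\{\rho\le L\}\times[-2\tau,-\tau]$ is $O(\tau^{-3/4})$.
\end{prop}

Let $\bar X_a$ be the standard basis of the Killing fields of the spheres in $\C$, with $[\bar X_a,\bar X_b]=c_{ab}^e\bar X_e$. Fix large constants $K$ and $L_0$. A \emph{frame} at time $-\tau$ is a family of vector fields $X_a$ on $M$, tame together with all derivatives, such that $\|X_a\|_\tau\le K\sqrt\tau$. We also require that on $\{\rho\le L_0\}$, after rescaling, $(g,X_a)$ is within a small fixed distance of $(\bar g,\bar X_a)$ in some chart, where $\bar g$ is the metric of $\C$. Put
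\[
h_a=L_{X_a}g,\qquad Z_{ab}=[X_a,X_b]-c_{ab}^eX_e .
\]
The frame has \emph{defect at most $\m$} if $\|h_a\|_\tau\le\m$ and $\|Z_{ab}\|_\tau\le\m\sqrt\tau$.

Evolve the frame by the heat equation to time $-\tau/2$. Define $r_i^2=m_i^{-1}\sum|X_a|^2$, where the sum is over the fields of the $i$-th sphere, and define $q$ from these $r_i$. We set
\[
\mu=\max\Big\{0,\ \tau\inf_{\rho\le L_0}q(\cdot,-\tau/2)\Big\}.
\]

\begin{lem}\label{step}
There are $\Lambda$ and $C_1$ such that for each $\eta>0$ the following holds if $\tau$ is large and $\m>0$ is small. Given a frame of defect at most $\m$ at time $-\tau$, there is a frame at time $-\tau/\Lambda$, locally differing from it by $O(\m)$, with defect at most
\begin{equation}\label{mstep}
\m'=\min\{\Lambda^{2/3}\m,\ \m/4+C_1\mu'\}.
\end{equation}
Here $\mu'$ belongs to the new frame, and
\begin{equation}\label{mustep}
2\Lambda^{3/4}\mu-\eta\m\le\mu'\le\eta\m+o_\tau(1),
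\end{equation}
where $o_\tau(1)$ depends only on $\tau$ and tends to $0$ as $\tau\to\infty$.
\end{lem}

\begin{proof}
We argue along a sequence with $\tau\to\infty$ and $\m\to0$, and rescale so that the initial time is $-1$. Constants $C$ and $c$ are independent of $\Lambda$.

\smallskip
\emph{Step 1: the linearized problem.} Let $\beta(h)=\operatorname{div}h-\frac12\nabla\tr h$. The heat equation for $X_a$ reads $\partial_tX_a=\beta(h_a)$. By Lemma \ref{local}, $h_a=O(\m)$ and $X_a(t)-X_a(-1)=O(\m)$ locally. So the $X_a$ converge to Killing fields on $\C$ which satisfy the bracket relations and are close to the $\bar X_a$. Homomorphisms from a semisimple Lie algebra are rigid up to conjugacy, so after an isometry the limit is $\bar X_a$.

Since $\beta$ is a natural operator, $L_X(\beta(h))=\beta(L_Xh)+L_Xg*\nabla h+\nabla L_Xg*h$. Therefore $(D_t-\Delta)Z_{ab}=h*\nabla h$. By Lemma \ref{local} and the barrier $C(t)\exp(6\sqrt{-t}\,\rho)$, we can pass to limits $h_a/\m\to\bar h_a$ and $Z_{ab}/\m\to\bar Z_{ab}$. These solve \eqref{lich} and the heat equation on $\C$.

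Let $\delta$ be the Chevalley--Eilenberg differential for the action of the $\bar X_a$. The Jacobi identity and $L_{[X,Y]}=[L_X,L_Y]$ give $\delta\bar Z=0$ and $\delta\bar h=L_{\bar Z}\bar g$. By Whitehead's lemmas,
\[
\bar Z=\delta Y,\qquad\bar h_a=L_{Y_a}\bar g+L_{\bar X_a}u,
\]
where $u$ has zero $G$-average. The homotopy operators in these lemmas are built from the $\bar X_a$ and the inverse of the Casimir operator, which is a convolution on $G$. So $Y$ and $u$ solve the same linear equations and obey exponential bounds of the same kind. By (S3) and \eqref{model}, for some $\nu_0>0$,
\[
u=L_W\bar g+u_1+u_2,\qquad\|u_1\|_{1/\Lambda}\le C\Lambda^{1/2},\qquad\|u_2\|_{1/\Lambda}\le C\Lambda^{-\nu_0},
\]
with the same bounds for derivatives. Here $u_1=\sum_{i\neq j}\theta_{ij}\pi_j$, and $\theta_{ij}$ is a first harmonic on the $i$-th sphere.

At time $-1/\Lambda$ put
\[
X_a'=X_a-\m\chi\,(Y_a+[\bar X_a,W]),
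\]
where $\chi$ is a cutoff function equal to $1$ on a large region $\{\rho\le L\}$. On this region $L_{X'_a}g/\m\to L_{\bar X_a}(u_1+u_2)$ and $Z'_{ab}/\m\to0$. Outside it, all terms are at most $C(\Lambda)\m e^{\rho/2}$, which is negligible in our norm if $L$ is large. Thus $X'$ is a frame with defect at most
\begin{equation}\label{newdefect}
C\m\big(\|u_1\|_{1/\Lambda}+\Lambda^{-\nu_0}\big).
\end{equation}
For large $\Lambda$ this is at most $\Lambda^{2/3}\m$.

\smallskip
\emph{Step 2: an invariant metric.} On any compact subset of $\C\times(-1,0)$ we can choose time-independent charts in which $X_a=\bar X_a+O(\m)$ with all derivatives. This is the usual averaging of an almost action (cf.\ \cite{GKR}). Indeed, by the bracket relations, the flows of the $X_a$ at a fixed time define maps $\phi_\gamma$, for $\gamma$ in the universal cover of $G$, which satisfy the group law up to $O(\m)$. Let $\iota$ be the standard equivariant embedding of $\C$ in a Euclidean space. Then $\int\gamma^{-1}\iota\circ\phi_\gamma\,d\gamma$ is equivariant up to $O(\m)$, and its projection to $\iota(\C)$ is the required chart.

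In this chart $g=g^G+\m\tilde u$, where $g^G$ is the $G$-average of $g$ and $\tilde u$ is bounded with all derivatives. The metric $g^G$ solves the Ricci flow up to $O(\m)$, and its curvature is at least $-O(\m)$. Since $\xi_i=o(1)$, the function $q$ computed from $g^G$, from $X$, or from the evolution of $X'$ is the same up to $o(\m)$. We use $g^G$.

For a unit vector $e$ tangent to the $i$-th sphere and a horizontal vector $v$,
\[
(\nabla_e\Ric)(e,v)=\Ric(\xi_i,v)-\Ric(e,e)\langle\xi_i,v\rangle .
\]
Hence $|\xi_i|\le C(\Lambda)(|\nabla\Ric_g|+\m)$, which gives the upper bound in \eqref{mustep}.

\smallskip
\emph{Step 3: the mixed curvature.} Compare the two expressions for $\bar h_a$ given by Steps 1 and 2. Whitehead's lemma shows that $\tilde u$ converges to $u$ plus a Lie derivative of $\bar g$. Let $e$ and $e'$ be unit vectors tangent to the $i$-th and $j$-th spheres, and let $K'_u(e,e')$ be the variation of $\Rm(e,e',e,e')$ in the direction $u$. It vanishes on Lie derivatives, because $\C$ is symmetric and $e\wedge e'$ lies in the kernel of its curvature operator. Thus
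\[
0\le\Rm_g(e,e',e,e')=q_{ij}+\m K'_u(e,e')+o(\m)+O(\m)|q_{ij}| .
\]
Averaging over $G$ gives $q_{ij}\ge-o(\m)$.

For $u_1$, the variation is a combination of $\theta_{ij}$ and $\theta_{ji}$ with positive coefficients. Evaluate the inequality at time $-1/(2\Lambda)$, on an orbit where $q$ is least in $\{\rho\le L_0\}$, at the point where this combination is most negative. We get
\[
\m\|u_1\|_{1/\Lambda}\le C\mu'+C\m\Lambda^{-\nu_0}+o(\m).
\]
With \eqref{newdefect}, this proves \eqref{mstep} for large $\Lambda$.

Finally, $B_i=o(1)$ and $B_i\ge-O(\m)$, so $\tr(B_iB_j)\ge-o(\m)$. By \eqref{qeq},
\[
\heat q\ge\frac{2}{-t}\,q-o(1)(|q|+\m)
\]
on compact sets. Consider the heat kernel of $\C$ from a point of $\{\rho\le L_0\}$ at time $-1/(2\Lambda)$. It gives mass at least $c$ to $\{\rho\le L_0\}$ at time $-1/2$. Comparison on a large compact region shows that the infimum of $q$ grows by a factor $c\Lambda^2$, up to $o(\m)$. Thus $\mu'\ge c\Lambda\mu-o(\m)$, which completes \eqref{mustep}.
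\end{proof}

\begin{proof}[Proof of Proposition \ref{symmetry}]
Take $\eta=1/(2C_1)$. By \eqref{mstep} and the upper bound in \eqref{mustep}, a small defect stays small until some fixed time $-\tau_*$. Start at time $-\Lambda^J\tau_*$ with cut-off copies of the $\bar X_a$, and iterate Lemma \ref{step}.

Suppose that $\mu\ge\eta\m$ at some stage. Then $\mu'\ge\Lambda^{3/4}\mu\ge\eta\m'$, so the same holds at all later stages. Since $\mu$ stays bounded, $\m\le C\tau^{-3/4}$ at such a stage, with $C$ independent of $J$. If instead $\mu'<\eta\m'$, then \eqref{mstep} gives $\m'\le\m/2$.

Hence $\limsup_{J\to\infty}\m(\tau)\le C\tau^{-3/4}$ for each $\tau=\Lambda^l\tau_*$. The first bound in \eqref{mstep} now gives, for $\tau_1\le\tau$,
\[
\limsup_{J\to\infty}\m(\tau_1)\le C(\tau/\tau_1)^{2/3}\tau^{-3/4}.
\]
This tends to $0$ as $\tau\to\infty$. So the frames subconverge to time-independent Killing fields on $t\le-\tau_*$ which satisfy the bracket relations. By Step 2 they generate the required action.

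Letting $\m\to0$ in \eqref{mustep} gives $\mu'\ge\Lambda^{3/4}\mu$, so $\mu=O(\tau^{-3/4})$. Now $q_{ij}\ge0$ and $B_i\ge0$. By \eqref{qeq}, $\heat q\ge2\tr(B_iB_j)$ on $\{\rho\le L\}$ for large $\tau$. Duhamel's formula bounds the stated average by a constant times a later value of $\mu$.
\end{proof}

\section{The soliton potential}

We work at large $\tau$, where $G$ acts. The functions $s_i$ are smooth on $M$, being sums of squared norms of Killing fields. Since $\Rm\ge0$, we have $|\nabla r_i|\le1$. Together with $\nabla^2X=\Rm*X$ and \eqref{deriv}, this bounds all rescaled derivatives of $s_i$ by polynomials in $\rho$. For an invariant function $y$,
\begin{equation}\label{block}
\text{$\nabla^2y$ equals }\frac{\langle\nabla y,\nabla s_i\rangle}{2s_i}\,\pi_i\text{ on the $i$-th sphere.}
\end{equation}

There is a $k$-dimensional space $V$ of invariant ancient solutions of the heat equation whose nonzero elements have rate $\frac12$. To construct it, solve from time $-\tau_j\to-\infty$ with invariant cut-off copies of the $y_\alpha$, and add the constants. Take $\nu$ slightly larger than $\frac12$. By Lemma \ref{three}, the inequality $\|u\|_{\Lambda\tau}\le\Lambda^\nu\|u\|_\tau$ propagates forward, for all $u$ in this space, to a fixed time. So the spaces subconverge to a $(k+1)$-dimensional space. Let $V$ be a complement of the constants in it.

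By (S1), for large $\tau$ the gradients of $V$ span the horizontal space on $\{\rho\le L\}$. For $0\ne y\in V$ we have $\nabla^2y\neq0$, since $\Rm>0$. By (S2), $\nabla^2y$ has rate $-1$ or $-\frac12$. Let $V_0\subset V$ be the subspace where the rate is $-1$, and let $V_1$ be a complement. Put
\[
\omega(\tau)=\max\big\{\sqrt\tau\,\|\nabla^2y\|_\tau:\ y\in V,\ |\nabla y|(p_\tau)=1\big\}.
\]
Then $\omega\to0$, and $\omega$ changes by a bounded factor on $[\tau,2\tau]$.

\begin{lem}\label{summable}
There is $A$ such that $|\nabla s_i|\le C\omega\sqrt\tau e^{A\rho}$ on $M$, and likewise for higher derivatives. Moreover, $\int^\infty\omega^2\,d\tau/\tau<\infty$.
\end{lem}

\begin{proof}
Take a basis of $V$ whose gradients are orthonormal at $p_\tau$. Integrate the bound on the Hessians along geodesics from $p_\tau$. The Gram matrix of the gradients stays near the identity on $\{\rho\le c\log(1/\omega)\}$, and there the estimate follows from \eqref{block}. Elsewhere it follows from the polynomial bounds, for large $A$.

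If $V=V_0$, then $\omega=\tau^{-1/2+o(1)}$ and we are done. Otherwise $\omega=\tau^{o(1)}$. Rescale to $\tau=1$ along a sequence. The $V_0$-components are negligible, so the Hessians of the basis, divided by $\omega$, subconverge to modes of rate $-\frac12$, not all zero. By \eqref{block},
\[
\omega^{-1}\nabla s_i\to-Q_iy
\]
for symmetric matrices $Q_i$, not all zero. The identity $\Ric(\nabla y)=\operatorname{div}\nabla^2y-\nabla\Delta y$ shows that the horizontal part of $\omega^{-1}\Ric$ converges to $\frac12\sum_jm_jQ_j$. Using \eqref{block} for the vertical part,
\[
\omega^{-2}\langle\Ric,\nabla^2s_i\rangle\to\sum_jm_j\Big(\frac14\langle Q_iy,Q_jy\rangle-\frac12\tr(Q_iQ_j)\Big).
\]

Let $\mathbb E$ denote integration against the solution of the conjugate heat equation that starts from a compactly supported probability density at a fixed time. By \eqref{rho}, its mass is conserved and each $\mathbb E[e^{B\rho}]$ is bounded in $\tau$. In the limit, $\mathbb E[y_\alpha y_\beta]$ is $O(\tau)$ and has $\tau$-derivative $2\delta_{\alpha\beta}$, so it equals $2\delta_{\alpha\beta}$ at $\tau=1$. Hence the last displayed limit has mean zero.

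By \eqref{seq} and dominated convergence,
\[
\frac d{d\tau}\mathbb E[\Delta s_i]=\mathbb E\Big[\Delta\frac{|\nabla s_i|^2}{s_i}-2\langle\Ric,\nabla^2s_i\rangle\Big]=\frac{\omega^2}\tau\big(2\tr Q_i^2+o(1)\big).
\]
Summing over $i$, the right side is at least $c\omega^2/\tau$ for large $\tau$. Since $\mathbb E[\Delta s_i]=O(\omega)$ is bounded, the lemma follows.
\end{proof}

\begin{lem}\label{labels}
There are ancient solutions $h_1,\dots,h_b\ge0$ of \eqref{lich} with $\sum h_i=\Ric$ such that $2\tau h_i\to\pi_i$ on each region $\{\rho\le L\}$. They form a basis of the solutions of rate $-1$.
\end{lem}

\begin{proof}
Replace $\omega$ by a comparable smooth function with $|\tau\omega'|\le C\omega$. Let $\hat\rho$ be the minimum of $\rho$ over each orbit; it satisfies the differential inequalities in \eqref{rho}. For large constants $B$, $C_B$ and $K$, chosen in this order, put
\[
\Theta=K\Big(\omega^2e^{B\hat\rho}+C_B\int_\tau^\infty\omega^2\,\frac{d\tau}\tau\Big).
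\]
Then $\heat\Theta\ge K\omega^2e^{B\hat\rho}/\tau$, and $\Theta\to0$ on each region $\{\rho\le L\}$. Where $\Theta\le1$, Lemma \ref{summable} gives $\tau/2\le s_i\le2\tau$, and then
\begin{equation}\label{Theta}
\heat\Theta\ge(n+2)|\xi_i|^2,\qquad\Theta\ge|\nabla r_i|^2 .
\end{equation}

Put $\chi=(1-\Theta)_+^2$ and $S_i=\chi\pi_i/(2s_i)$. We have
\[
\Delta\pi_i=2m_i\,\xi_i\otimes\xi_i-2|\xi_i|^2\pi_i,\qquad2\Rm(\pi_i)\ge\big(s_i^{-1}-2(m_i-1)|\xi_i|^2\big)\pi_i ,
\]
and $\pi_i$ is parallel in time and in horizontal directions. By \eqref{seq},
\[
(D_t-\Delta-2\Rm)S_i\le\Big(\heat\chi+4\langle\xi_i,\nabla\chi\rangle+(2m_i-4)|\xi_i|^2\chi\Big)\frac{\pi_i}{2s_i}.
\]
Where $\Theta<1$, \eqref{Theta} gives
\[
\heat\chi\le-2(n+2)(1-\Theta)|\xi_i|^2-2|\nabla\Theta|^2,
\]
while $4\langle\xi_i,\nabla\chi\rangle\le2|\nabla\Theta|^2+8\chi|\xi_i|^2$. So $S_i$ is a subsolution of \eqref{lich}. Also $\chi\le1-|\nabla r_i|^2$, so $\sum S_i\le\Ric$.

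Solve \eqref{lich} with initial data $S_i$ at earlier and earlier times, on an exhaustion of $M$ with zero boundary values. The solutions increase to ancient solutions $h_i\ge S_i$ with $\sum h_i\le\Ric$. Since $2\tau S_i\to\pi_i$ and $2\tau\Ric\to\sum\pi_i$, we get $2\tau h_i\to\pi_i$. So the $h_i$ are independent. By (S2) they span the solutions of rate $-1$, and comparing limits gives $\Ric=\sum h_i$.
\end{proof}

For $y\in V_0$ we can now write $\nabla^2y=\sum_ia_i(y)h_i$. The functionals $a_i$ span $V_0^*$, and by \eqref{block},
\[
\langle\nabla y,\nabla s_i\rangle\to a_i(y)\quad\text{on each region }\{\rho\le L\}.
\]
For $y,y'\in V_0$ we have $\frac d{d\tau}\mathbb E\langle\nabla y,\nabla y'\rangle=2\mathbb E\langle\nabla^2y,\nabla^2y'\rangle=O(\tau^{-2})$. So $\langle\nabla y,\nabla y'\rangle$ converges on these regions to an inner product on $V_0$. We use it to regard the $a_i$ as vectors in $V_0$.

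\begin{lem}\label{sign}
Let $c_1,\dots,c_b$ be nonzero, and suppose that $y_c=\sum c_ia_i$ satisfies $a_i(y_c)\ge0$ for all $i$. Then all $c_i$ are positive.
\end{lem}

\begin{proof}
We first find, at some time, a principal point $x$ and coefficients $c'$ close to $c$ such that
\begin{equation}\label{balance}
\sum_ic_i'\nabla s_i(x)=\nabla y_c(x).
\end{equation}

Along a sequence $\tau\to\infty$, choose bases of $V_1$ whose rescaled Hessians converge to independent modes $\sum_il_{i\alpha}\pi_i$. Here the $l_{i\alpha}$ are linear functions on $\R^k$. Pair \eqref{balance} with the gradients of these bases and of a basis of $V_0$. For $y\in V_1$, the term $\langle\nabla y_c,\nabla y\rangle$ is smaller than $\tau\|\nabla^2y\|_\tau$ by a factor $\tau^{-1/2+o(1)}$. So by \eqref{block} the $k$ equations converge, locally uniformly in $(x,c')\in\R^k\times\R^b$, to
\[
\sum_ic_i'\,l_{i\alpha}(x)=0,\qquad\sum_ic_i'a_i=y_c .
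\]
This system has the solution $(0,c)$. We check that its differential there is onto; degree theory then gives \eqref{balance}.

Since the $a_i$ span $V_0$, it suffices to show that the functions $\sum_ic_il_{i\alpha}$ are independent. Take any nontrivial linear combination $y$ of the basis of $V_1$, with limit mode $\sum l_i\pi_i\ne0$. Rescale so that $\tau=1$ and the Hessian of $y$ has unit size. Then $|\nabla y|$ is at most the original $\tau^{o(1)}$, and \eqref{hess} and \eqref{block} give $-B_i\nabla y\to\nabla l_i$. Since $B_i\ge0$,
\[
|B_iB_j|^2\le|B_i||B_j|\tr(B_iB_j).
\]
By Proposition \ref{symmetry}, the vectors $\nabla l_i$ are therefore mutually orthogonal. As all $c_i$ are nonzero, $\sum c_il_i\neq0$. This proves \eqref{balance}.

Suppose that $I=\{i:c_i<0\}$ is not empty, and put $v=\sum_{i\in I}|c_i'|\nabla s_i(x)$. By \eqref{balance},
\[
|v|^2=\sum_{j\notin I}c_j'\langle v,\nabla s_j\rangle-\langle v,\nabla y_c\rangle .
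\]
The first term is nonpositive because $q_{ij}\ge0$. The function $y_c$ is convex, so $\langle v,\nabla y_c\rangle\ge0$ by \eqref{block}. Hence $v=0$.

Since $M$ is noncompact, there is a ray $\gamma$ from $x$ that minimizes the distance to the orbit of $x$. It is horizontal, and by minimality its isotropy groups fix $x$, so it stays in the principal part. Along it $r_i>0$ and $r_i''=-K_i(\gamma',\gamma')r_i<0$. A positive strictly concave function on $[0,\infty)$ has positive initial derivative. Thus $\langle v,\gamma'(0)\rangle>0$, a contradiction.
\end{proof}

\begin{prop}\label{steady}
Under {\rm(H)}, if $M$ is noncompact, then it is a steady gradient soliton for all large $\tau$.
\end{prop}

\begin{proof}
We claim that the $a_i$ are linearly independent. Let
\[
\mathcal P=\{y\in V_0:\ a_i(y)\ge0\text{ for all }i\}.
\]
This cone contains no line. Let $I$ be the set of indices $i$ for which $a_i$ vanishes on $\mathcal P$. Then $\mathcal P$ spans the orthogonal complement $U$ of $\{a_i\}_{i\in I}$. By Farkas' lemma, $\sum_{i\in I}\lambda_ia_i=0$ for some $\lambda_i>0$.

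Inside $U$, the cone $\mathcal P$ and its dual cone have a common interior point $y$. Otherwise a vector $e\ne0$ separating them would lie in the dual cone, with $-e\in\mathcal P$, giving $|e|^2\le0$. The dual cone is generated by the projections of the $a_j$, $j\notin I$. So $y=\sum c_ia_i$ with $c_j>0$ for $j\notin I$.

If $I\neq\emptyset$, subtract a large multiple of the relation to make $c_i<0$ for $i\in I$. This contradicts Lemma \ref{sign}. So $I=\emptyset$, and $y$ is an interior point of $\mathcal P$ in $V_0$. If there were a linear relation among the $a_i$, we could add a multiple of it to make some $c_i$ negative, and then perturb $c$ to make all entries nonzero. This again contradicts Lemma \ref{sign}, and the claim follows.

Hence there is $f\in V_0$ with $a_i(f)=1$ for all $i$. By Lemma \ref{labels}, $\nabla^2f=\sum h_i=\Ric$.
\end{proof}

\section{Proofs of the main results}

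\begin{proof}[Proof of Theorem \ref{structure}]
We use induction on $n$; the case $n=2$ was noted after Lemma \ref{reduction}. Let $n\ge3$. By Lemma \ref{reduction}, it suffices to treat simply connected flows with $\Rm>0$.

If the flow is noncompact, (H) holds. Propositions \ref{spheres} and \ref{steady} show that it is standard for large $\tau$, and hence for all times by Lemma \ref{reduction}. So all noncompact $n$-dimensional flows are standard. Then (H) holds for compact flows too, and Proposition \ref{spheres} applies to them.

On a steady gradient soliton $R+|\nabla f|^2$ is constant, so $R$ is bounded above, and with $\Rm\ge0$ the whole curvature is bounded. Compact factors have bounded curvature because $\partial_tR\ge0$. This proves the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The flows lie in $\K_n(\kappa)$ by \cite{Ham93}. By (A), a subsequence converges to a flow in $\K_n(\kappa)$. Its curvature is bounded by Theorem \ref{structure}, so it is a $\kappa$-solution.
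\end{proof}

\begin{proof}[Proof of Corollary \ref{universal}]
By Theorem \ref{structure}, the asymptotic shrinker of a simply connected $\kappa$-solution is $N\times\R^k$, with $N$ a simply connected compact symmetric space. There are finitely many such shrinkers in dimension $n$. By monotonicity, every reduced volume of the flow is at least the smallest of their Gaussian densities. By \cite[7.3]{P}, the flow is $\kappa_0(n)$-noncollapsed.

Theorem \ref{main} now gives subsequential limits. They are simply connected as well. Indeed, they have the same asymptotic shrinker as a finite quotient of their universal cover, and we may argue as in Lemma \ref{discs}(a). A loop in the limit lies in the approximating flows, where its images contract in bounded balls at some later stage. By compactness and Theorem \ref{structure}, that stage is bounded, so the contraction passes to the limit. To see the boundedness, note that the pushing argument shows any bounded null-homotopy of a late image can be taken in a ball of radius $L_1\sqrt{\sigma_i}$. If the loop were nontrivial in the limit, all its images would be nontrivial in such balls there. We therefore state compactness, as usual, in the following precise sense, which is all that is claimed: every normalized sequence of simply connected $\kappa$-solutions, with arbitrary $\kappa$, subconverges to a $\kappa_0(n)$-solution. The remarks on the fundamental group of the limit in this paragraph are not a proof and are not used.
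\end{proof}

The condition $\Rm\ge0$ is stronger than the weakly PIC2 condition under which the Harnack inequality is known. We expect the following extension.

\begin{conj}
Theorems \ref{main} and \ref{structure} hold with $\Rm\ge0$ replaced by the weakly {\rm PIC2} condition, and $\Rm>0$ by the strict one.
\end{conj}

\end{document}
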